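\documentclass[letterpaper]{article}
\usepackage[left=1.4in,right=1.4in,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\aaa}{\mathfrak{a}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\df}[1]{\textbf{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
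\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{The degrees of integral points and\\ Bertini's theorem over rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine, up to finitely many exceptions, the degrees of the number fields over which an open arithmetic variety has integral points. The answer is given by an Artin symbol in a finite abelian cover of the boundary, and it requires no conjecture and no rationality hypothesis. We deduce a smooth Bertini theorem over rings of integers of prescribed degree, in which the only obstruction is a Chern class. In particular, smooth hypersurfaces, and smooth projective threefolds with any finite fundamental group, exist over rings of integers of every sufficiently large degree. The proofs use an arithmetic form of the Whitney trick, the geometric sieve, Wiesend's class field theory, and the real and $2$-adic geometry of discriminants.

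\paragraph{Mathematics Subject Classification 2020.}
Primary: 11G35, 11G45, 14C25. Secondary: 14F22, 14G25.
\end{abstract}

\tableofcontents

\section{Introduction}

Many moduli problems have no solution over $\ZZ$. There is no elliptic curve over $\ZZ$ by a theorem of Tate, and no curve of positive genus by Abrashkin and Fontaine~\cite{Fon}. It is unknown whether a hypersurface of positive dimension and degree at least $3$ can be smooth over $\ZZ$; see Chenevier~\cite{Che}. On the other hand, the local-global principle of Rumely~\cite{Rum} and Moret-Bailly~\cite{MB} produces such objects over the ring of integers of \emph{some} number field. Its proof raises a line bundle to a power in order to kill an ideal class, and it gives no control over the primes dividing the degree of the field.

Some loss of control is unavoidable, because a reciprocity law can force every integral point to have degree divisible by a fixed integer. The familiar source of such laws is the Brauer group. Antieau and Meier~\cite{AM} proved that $\Br(\mathcal{M}_{1,1})=0$ over $\ZZ$, and Bartling and Ito~\cite{BI} proved the same for the stacks of stable curves of genus at least $2$. In agreement with the first result, Takeshi~\cite{Tak} constructed elliptic curves with everywhere good reduction over fields of prescribed degree. In this paper, we show in general that abelian reciprocity laws along the boundary account for all divisibility conditions imposed by integrality, and we compute these laws for complements of discriminants.

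Here are some consequences, beginning with one that is elementary.

\begin{theorem}\label{thm:sample}
Fix one of the following kinds of object. For every sufficiently large integer $d$, there are infinitely many number fields $K$ of degree $d$ for which such an object exists as a smooth projective scheme over $\OO_K$:
\begin{enumerate}
\item[\emph{(1)}] a curve of a given genus $g\geq 1$;
\item[\emph{(2)}] a complete intersection in $\PP^n$ of given degrees $m_1,\ldots,m_r\geq 3$, where $r\leq n$;
\item[\emph{(3)}] a threefold whose geometric generic fiber has a given finite fundamental group $G$ and has Brauer group $\H^2(G,\QQ/\ZZ)$;
\item[\emph{(4)}] a complete intersection curve in $Y_{\OO_K}$, where $Y$ is a given connected smooth projective $\ZZ$-scheme of relative dimension at least $2$ with $Y(\RR)\neq\emptyset$.
\end{enumerate}
\end{theorem}

To state the main result, let $k$ be a number field with ring of integers $\OO$. Let $X$ be an integral projective flat $\OO$-scheme of dimension at least $2$, and let $U\subseteq X$ be an open subscheme which is dense in every fiber. Write $D=X-U$, with its reduced structure. Fix a closed subset $B\subseteq D$ of codimension at least $2$ in $X$ such that, along $D^\circ=D-B$, the scheme $X$ is regular and $D$ is a regular divisor. Such a subset exists whenever $X$ is normal. A $1$-cycle $z$ on $X$ is \df{admissible} if its support misses $B$ and none of its components lies in $D$. It then has an intersection cycle $z\cdot D\in Z_0(D^\circ)$. Finally, let $\delta(U)$ be the greatest common divisor of the degrees $[K:k]$ for which $U(\OO_K)\neq\emptyset$.

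\begin{theorem}\label{thm:main}
Let $W_1,\ldots,W_s$ be the connected components of $D^\circ$. There is a finite quotient $A$ of $\bigoplus_i\pi_1^{\ab}(W_i)$, in which all complex conjugations are trivial, with the following properties. Write $\partial z\in A$ for the Artin symbol of $z\cdot D$.
\begin{enumerate}
\item[\emph{(1)}] An admissible cycle $z$ is rationally equivalent to a cycle disjoint from $D$ if and only if $\partial z=0$.
\item[\emph{(2)}] Suppose that $U_k$ is smooth and geometrically connected. Then $\delta(U)$ is the least positive degree of an admissible cycle $z$ with $\partial z=0$. For every sufficiently large multiple $d$ of $\delta(U)$, there are infinitely many extensions $K/k$ of degree $d$ which are generated by a point of $U(\OO_K)$.
\item[\emph{(3)}] If $X$ is regular, every $1$-cycle is rationally equivalent to an admissible one. If $B=\emptyset$, then $A=\CH_0(D)$.
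\end{enumerate}
\end{theorem}

Our principal application concerns Bertini's theorem. Let $Y$ be smooth and projective over $\OO$, of relative dimension $n$ and with geometrically connected fibers. Let $E$ be a vector bundle of rank $r$ on $Y$, where $1\leq r\leq n$. We assume that its sections separate $2$-jets at one point and $1$-jets at two points in every geometric fiber, as is the case after any sufficiently ample twist. Let $U(Y,E)$ be the scheme of sections, up to scalars, whose zero scheme is smooth of codimension $r$. On $P=\PP(E)$, let $J$ be the bundle of relative $1$-jets of $\OO_P(1)$, which has rank $n+r$. Define $e(Y,E)$ to be the order of
$$c_{n+r}(J)\quad\text{in}\quad\CH_0(P)\big/\bigl(c_{n+r-1}(J)\cdot\Pic(\OO)\bigr).$$
The group $\CH_0(P)$ is finite by Kato and Saito~\cite{KaS}.

\begin{theorem}\label{thm:bertini}
Put $\delta=\delta(U(Y,E))$ and $e=e(Y,E)$. Then $e$ divides $\delta$.
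\begin{enumerate}
\item[\emph{(1)}] If $n-r$ is odd and $Y$ has a real point, then $\delta=e$.
\item[\emph{(2)}] If $n-r$ is odd, then $\delta$ divides $we$, where $w$ is the number of roots of unity in $k$.
\item[\emph{(3)}] If $k=\QQ$, if $Y$ has a real point, and if $\H^1(Y_{\overline{\QQ}},\QQ/\ZZ)=0$, then $\delta=1$, whatever the parity of $n-r$.
\end{enumerate}
\end{theorem}

A section with smooth zero scheme gives a nowhere vanishing section of $J$, so the Chern class is an evident obstruction. Part (1) says that in large degree it is the only one.

The closest earlier result to Theorem~\ref{thm:main} that we know is the moving lemma of Gabber, Liu, and Lorenzini~\cite{GLL15}, which moves an unspecified multiple of a $1$-cycle off a closed subset. Theorem~\ref{thm:main} identifies exactly which multiples can be moved. Upper bounds for the degree of an integral point on the complement of a hypersurface were studied by Ern\'e~\cite{Ern}. Autissier~\cite{Aut} proved arithmetic Bertini theorems after a finite extension of the base, and Poonen~\cite{Poo04} discussed the failure of the smooth Bertini theorem over $\ZZ$ itself.

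The proof of Theorem~\ref{thm:main} has two parts. The first is modeled on the Whitney trick. A curve and a divisor have complementary dimensions in $X$, and we show that intersection points of opposite signs can be cancelled. We glue the two branches together and pass an arithmetic surface through the resulting curve. If the surface meets $D$ in a scheme finite over $\ZZ$, then this intersection has an affine neighborhood, on which one finds the required rational function. Surfaces of this kind, and the device of embedding a curve in $X\times\PP^M$, come from~\cite{MB,GLL13,GLL15}. The second part shows that the resulting obstruction satisfies a reciprocity law on every curve in $D^\circ$. By the class field theory of Wiesend~\cite{Wie} and Kerz--Schmidt~\cite{KS}, it is therefore an Artin symbol.

For Theorem~\ref{thm:bertini}, the divisor $D$ is a discriminant, and it is birational to a projective bundle over $P$. A character of $A$ is trivial at real points, which prevents it from ramifying along the loci of cuspidal and binodal sections. So it comes from $P$, where it can be evaluated on the Chern class. When $n-r$ is even, the discriminant is non-reduced modulo $2$ and a local computation is needed as well.

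We do not estimate how large $d$ must be. In particular, our results do not decide whether there is a smooth hypersurface of positive dimension and degree at least $3$ over $\ZZ$, or a smooth proper $\ZZ$-scheme with non-zero Brauer group, a question raised in~\cite{BI}. They show that such objects cannot be excluded by any argument that also applies to all fields of degree prime to a fixed integer.

\paragraph{Conventions.}
Dimension means Krull dimension, and Chow groups of schemes of finite type over $\ZZ$ are graded by it; see~\cite[Section~20.1]{Ful}. The degree of a $1$-cycle is the degree over $k$ of its generic fiber. We distinguish between a closed subset which is a \emph{finite set} and one which is \emph{finite over $\ZZ$}. A real point of an $\OO$-scheme is a $k_v$-point for a real place $v$ of $k$. Characters take values in $\QQ/\ZZ$. The Artin symbol of a closed point is its Frobenius element. The notation $X$, $U$, $D$, $B$, $D^\circ$ is as above throughout.

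\section{Arithmetic surfaces through curves}\label{sec:surfaces}

This section provides the surfaces on which our rational equivalences take place. We use the following form of Ekedahl's geometric sieve; see~\cite{Eke} or~\cite[Theorem~3.1]{Poo03}.

\begin{proposition}[Ekedahl]\label{prop:sieve}
Let $Z\subseteq\mathbb{A}^N_\ZZ$ be closed of codimension at least $2$, and suppose that $Z(\FF_p)\neq\FF_p^N$ for every prime $p$. Then some section of $\mathbb{A}^N_\ZZ$ is disjoint from $Z$.
\end{proposition}

\begin{lemma}\label{lem:surface}
Let $Q$ be an integral projective flat $\ZZ$-scheme of dimension $m+2$, where $m\geq 0$. Let $C\subseteq Q$ be a reduced closed subscheme of dimension at most $1$. Let $\Sigma\subseteq C$ be a finite set of closed points which meets every irreducible component of $C$ and along which $Q$ is regular. For each $\sigma\in\Sigma$, let $T_\sigma$ be a plane in the Zariski tangent space of $Q$ containing that of $C$. Let $F,F'\subseteq Q$ be closed subsets, each meeting $C$ in a finite set. Assume that $\dim F\leq m$ and that the fibers of $F'\to\Spec\ZZ$ have dimension at most $m$. Then there is a reduced closed subscheme $S\supseteq C$ of pure dimension $2$ such that
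\begin{enumerate}
\item[\emph{(i)}] every irreducible component of $S$ meets $\Sigma$, and $S$ is regular at each $\sigma\in\Sigma$ with tangent space $T_\sigma$;
\item[\emph{(ii)}] $S\cap F$ is a finite set;
\item[\emph{(iii)}] $S\cap F'$ is finite over $\ZZ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a projective embedding of $Q$. For each $\sigma$, choose elements $t_{\sigma,1},\ldots,t_{\sigma,m}$ of the ideal $\mathcal{I}_{C,\sigma}$ whose classes modulo $\mm_\sigma^2$ cut out $T_\sigma$. We construct forms $f_1,\ldots,f_m$ vanishing on $C$, with $f_i\equiv t_{\sigma,i}$ modulo $\mm_\sigma^2$ in a local trivialization. We require that $F_i=F\cap V(f_1,\ldots,f_i)$ and the fibers of $F_i'=F'\cap V(f_1,\ldots,f_i)$ have dimension at most $m-i$. The union $S$ of the components of $V(f_1,\ldots,f_m)$ which meet $\Sigma$ then has all the stated properties.

Suppose that $f_1,\ldots,f_{i-1}$ have been chosen. Pick a closed point outside $C$ on each positive-dimensional component of $F_{i-1}$. Let $\mathcal{J}$ be the product of $\mathcal{I}_C$ with the ideals of these points and of the points of $\Sigma$. By Serre vanishing, for every large $N$ there is a section $f^0\in\H^0(Q,\mathcal{I}_C(N))$ which has the prescribed classes along $\Sigma$ and does not vanish at the chosen points. The same holds for every element of $f^0+\Lambda$, where $\Lambda=\H^0(Q,\mathcal{J}(N))$. This takes care of $F_i$.

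View $f^0+\Lambda$ as the set of sections of an affine space over $\ZZ$, and put $\rho=m-i+1\geq 1$. Let $Z$ be the locus in this affine space over which $F'_{i-1}\cap V(f)$ has fiber dimension $\rho$. It is closed by properness. Over an algebraically closed field $\kappa$, it is the union of the affine subspaces $\{f:f|_R=0\}$, where $R$ runs over the $\rho$-dimensional components of $(F'_{i-1})_\kappa$. The number of these components is at most some $b$ independent of $\kappa$ and $N$.

Choose $N_0$ such that $\mathcal{J}(N_0)$ is globally generated. Since $V(\mathcal{J})\cap F'$ is a finite set, some section of $\mathcal{J}(N_0)$ does not vanish on $R$. Its products with forms of degree $N-N_0$ span a space of dimension at least $N-N_0+1$ on $R$. Hence each of the affine subspaces is empty or has codimension at least $N-N_0+1$. The proportion of $\FF_p$-points lying in $Z$ is therefore at most $bp^{-(N-N_0+1)}$. For large $N$, Proposition~\ref{prop:sieve} provides $f_i$.
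\end{proof}

Condition (iii) is useful because of the next lemma, which is the place where the finiteness of class numbers enters.

\begin{lemma}\label{lem:affine}
Let $S$ be a projective $\ZZ$-scheme and $\Gamma\subseteq S$ a closed subscheme finite over $\ZZ$. Every open neighborhood of $\Gamma$ contains an affine open neighborhood of $\Gamma$.
\end{lemma}

\begin{proof}
Let $Z$ be the complement of the given neighborhood. The group $\Pic(\Gamma)$ is finite. So, by Serre vanishing, for $N$ large and divisible there is a section of $\OO_S(N)$ which vanishes on $Z$ and generates along $\Gamma$. Its non-vanishing locus is affine.
\end{proof}

\begin{lemma}\label{lem:moving}
If $X$ is regular, every $1$-cycle on $X$ is rationally equivalent to an admissible cycle.
\end{lemma}

\begin{proof}
Let $C\subseteq X$ be an integral curve with generic point $\eta$, and suppose first that $C\subseteq D$. A regular local ring of dimension at least $2$ has infinitely many non-associate regular parameters, so one of them does not divide a given non-zero element. By induction, $\OO_{X,\eta}$ has a quotient which is a discrete valuation ring and in which the ideal of $D$ is non-zero. This quotient defines an integral surface $S\not\subseteq D$ through $C$. Choose a rational function $g$ on $S$ which is a uniformizer at $\eta$ and a unit at the generic points of the other curves in $S\cap D$. Then $[C]-\dv(g)$ has no component in $D$.

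Now suppose that $C\not\subseteq D$. Embed the normalization $\widetilde{C}$ in $X\times\PP^M$ over $X$. Lemma~\ref{lem:surface}, with $F=B\times\PP^M$ and $F'=\emptyset$, gives an integral surface $S\supseteq\widetilde{C}$ which is regular along $\widetilde{C}\cap F$ and meets $F$ in a finite set. Consider the semilocal ring of $S$ at this set and at the generic points of $S\cap(D\times\PP^M)$. In it, the ideal of $\widetilde{C}$ is invertible, and hence has a generator $g$. The push-forward of $[\widetilde{C}]-\dv(g)$ to $X$ is admissible.
\end{proof}

\section{Cancellation of intersection points}\label{sec:cancel}

For $1$-cycles $z$ and $z'$ on $X$, write $z\equiv z'$ if $z-z'$ is rationally equivalent to a cycle disjoint from $D$. The aim of this section is the following statement.

\begin{proposition}\label{prop:cancel}
If $z$ is admissible and $z\cdot D=0$ in $Z_0(D^\circ)$, then $z\equiv 0$.
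\end{proposition}

It will be important to represent cycles by maps which need not be birational onto their images.

\begin{definition}
An \df{admissible curve} is a finite morphism $C\to X$, where $C$ is regular of pure dimension $1$, such that the image misses $B$ and no component maps into $D$. We do not require $C$ to be connected. We write $[C]$ for the push-forward cycle and $C_D=C\times_XD$. The curve is \df{transverse} if the zero-dimensional scheme $C_D$ is reduced.
\end{definition}

Note that $[C]\cdot D$ is the push-forward of the cycle of $C_D$.

\begin{lemma}\label{lem:transverse}
For every admissible curve $C$ there is a transverse curve $C'$ with $[C']\equiv[C]$ and $[C']\cdot D=[C]\cdot D$. If $C_D$ has a reduced point over $x\in D^\circ$ with residue field $\kappa(x)$, then we can arrange the same for $C'_D$.
\end{lemma}

\begin{proof}
Discard the components of $C$ which miss $D$, and embed $C$ in $Q=X\times\PP^M$ over $X$. Put $F'=D\times\PP^M$ and $\Sigma=C\cap F'$. At each $\sigma\in\Sigma$, choose a plane which contains the tangent line of $C$ and is not tangent to $F'$. Let $S$ be given by Lemma~\ref{lem:surface}, and let $\Gamma=S\cap F'$. By Lemma~\ref{lem:affine}, there is an affine neighborhood $\Spec R$ of $\Gamma$ in $S$ on which the ideal $\aaa$ of $C$ is invertible. Let $I\subseteq R$ be the ideal of $\Gamma$.

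At $\sigma$, choose regular parameters $u,t$ of $S$ such that $t$ generates $I$. A generator $a$ of $\aaa$ satisfies $a\equiv\epsilon u^\ell$ modulo $t$, where $\epsilon$ is a unit and $\ell$ is the length of $C_D$ at $\sigma$. Choose a binary form $\Phi(u,t)$ of degree $\ell$, monic in $u$, such that $\Phi(u,1)$ is separable over $\kappa(\sigma)$. By the Chinese remainder theorem, there is an element $h\in I\aaa^{-1}$ with
$$(1+h)a\equiv\epsilon\,\Phi(u,t)\pmod{\mm_\sigma^{\ell+1}}$$
at every $\sigma$. The function $g=1+h$ is non-zero on each component of $S$, and it is a unit along $\Gamma-\Sigma$.

The cycle $[C]+\dv(g)$ meets $\Gamma$ only in $\Sigma$. Near $\sigma$, it is the divisor of $ga$. Since $ga\equiv a$ modulo $t$, its intersection multiplicity with $\Gamma$ is still $\ell$. In the blow-up of $\sigma$, its strict transform lies in the chart $u=tu'$, and its equation there is congruent to $\epsilon\,\Phi(u',1)$ modulo $t$. So the strict transform is regular at the points over $\sigma$, with uniformizer $t$. Let $C'$ be the normalization of the union of those components of $[C]+\dv(g)$ which meet $\Gamma$. None of them lies in $F'$, so none is contracted in $X$, and $C'$ is a transverse curve with the required properties. If $\ell=1$, the point of $C'$ over $\sigma$ has residue field $\kappa(\sigma)$.
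\end{proof}

\begin{lemma}\label{lem:through}
For every closed point $x\in D^\circ$, there is a connected transverse curve $C$ such that $C_D$ has a point over $x$ with residue field $\kappa(x)$.
\end{lemma}

\begin{proof}
Choose successively $\dim X-1$ forms vanishing at $x$ whose germs, together with an equation of $D$, are a regular system of parameters. By Serre vanishing, we can ask each form not to vanish identically on any component of the intersection of $B$ with the preceding hypersurfaces. As $\dim B\leq\dim X-2$, the final intersection misses $B$. The normalization of its component through $x$ is an admissible curve. Apply Lemma~\ref{lem:transverse}, and keep one connected component.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $C^+$ and $C^-$ be transverse curves. If $C^+_D$ and $C^-_D$ are isomorphic over $X$, then $[C^+]\equiv[C^-]$.
\end{lemma}

\begin{proof}
Discard the components which miss $D$, and identify both $C^\pm_D$ with a scheme $\Sigma$. Let $C$ be obtained by gluing $C^+$ and $C^-$ along $\Sigma$. It is the relative spectrum over $X$ of the coherent algebra $\OO_{C^+}\times_{\OO_\Sigma}\OO_{C^-}$, so it is reduced and finite over $X$. Its maximal ideal at $\sigma\in\Sigma$ is the product of those of $C^+$ and $C^-$. Hence its tangent space at $\sigma$ is a plane.

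Embed $C$ in $X\times\PP^M$ over $X$, and apply Lemma~\ref{lem:surface} with these planes and with $F'=D\times\PP^M$. Let $\Gamma=S\cap F'$. Choose an affine neighborhood of $\Gamma$ in $S$ on which the ideals $\aaa_\pm$ of $C^\pm$ are invertible. Both ideals generate the ideal of $\Sigma$ in $\OO_\Gamma$, and this ideal is invertible because $\Gamma$ is a regular curve at each $\sigma$. Thus $\aaa_-\aaa_+^{-1}\otimes\OO_\Gamma$ is free. Since the neighborhood is affine, a generator lifts to an element $g\in\aaa_-\aaa_+^{-1}$, which generates this fractional ideal near $\Gamma$. Every component of $S$ meets $\Gamma$, so $g$ is non-zero on each of them. The cycle $[C^+]-[C^-]+\dv(g)$ is disjoint from $\Gamma$, and we push it forward to $X$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cancel}]
By Lemma~\ref{lem:transverse}, we may assume that $z=[C^+]-[C^-]$ with $C^\pm$ transverse. Let $\mathcal{G}$ be the free abelian group on the isomorphism classes of pairs $(x,\kappa)$, where $x\in D^\circ$ is a closed point and $\kappa$ is a finite extension of $\kappa(x)$. The schemes $C^\pm_D$ define an element
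$$\gamma=[C^+_D]-[C^-_D]\in\mathcal{G},$$
whose image under $(x,\kappa)\mapsto[\kappa:\kappa(x)]\,x$ is $z\cdot D=0$. By Lemma~\ref{lem:glue}, it is enough to make $\gamma$ zero without changing $z$.

Let $(x,\kappa)$ be a pair, and put $f=[\kappa:\kappa(x)]$. Take a curve $C$ as in Lemma~\ref{lem:through}, with its point $y$ over $x$. By weak approximation and Krasner's lemma, the function field of $C$ has a separable extension of degree $f$ in which $y$ is inert and all other points of $C_D$ split completely. The normalization $C'$ of $C$ in this extension is transverse, and $[C']=f[C]$. Add $C'$ to $C^-$ and add $f$ copies of $C$ to $C^+$. This leaves $z$ unchanged, and it changes $\gamma$ by $f\cdot(x,\kappa(x))-(x,\kappa)$. Exchanging the roles of $C^\pm$ gives the opposite change. After finitely many steps, $\gamma$ involves only pairs $(x,\kappa(x))$. It is then zero, since its image in $Z_0(D^\circ)$ is zero.
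\end{proof}

\section{The obstruction group}\label{sec:cft}

\begin{definition}
The \df{obstruction group} is
$$A=Z_0(D^\circ)\big/\{z\cdot D:\ z\text{ admissible and rationally equivalent to }0\text{ on }X\}.$$
For $z$ admissible, $\partial z$ is the class of $z\cdot D$ in $A$.
\end{definition}

\begin{corollary}\label{cor:criterion}
An admissible cycle $z$ satisfies $z\equiv 0$ if and only if $\partial z=0$.
\end{corollary}

\begin{proof}
If $z$ is rationally equivalent to a cycle $z'$ disjoint from $D$, then $z\cdot D=(z-z')\cdot D$ is zero in $A$. Conversely, if $z\cdot D=z_0\cdot D$ with $z_0$ admissible and rationally trivial, apply Proposition~\ref{prop:cancel} to $z-z_0$.
\end{proof}

It remains to show that $A$ is a Galois group. We first exhibit enough relations in it.

\begin{lemma}\label{lem:relation}
Let $S\subseteq X$ be an integral surface, not contained in $D$, which meets $B$ in a finite set. Let $\Gamma_j$ be the integral curves in $S\cap D$, and let $m_j$ be their multiplicities in the Cartier divisor $D|_{S-B}$. If a rational function $g$ on $S$ is a unit along $S\cap B$ and at the generic points of the $\Gamma_j$, then
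$$\sum_jm_j\dv(g|_{\Gamma_j})=0\quad\text{in }A.$$
\end{lemma}

\begin{proof}
The cycle $\dv(g)$ is admissible. On $S-B$, the Cartier divisors $D$ and $\dv(g)$ meet properly, so their intersection product is commutative at the level of cycles; see the proof of~\cite[Theorem~2.4]{Ful}. The displayed sum is therefore $\dv(g)\cdot D$.
\end{proof}

For an integral closed curve $C\subseteq D^\circ$, let $C_\infty$ be the finite set of places of the global field $\kappa(C)$ with no center on $C$, archimedean places included.

\begin{lemma}\label{lem:modulus}
There is a modulus $\mathfrak{f}$, supported at the non-archimedean places in $C_\infty$, such that $\dv(g)=0$ in $A$ for all $g\in\kappa(C)^\times$ with $g\equiv 1\pmod{\mathfrak{f}}$.
\end{lemma}

\begin{proof}
Let $\overline{C}$ be the closure of $C$ in $X$. Choose a regular closed point $\sigma$ of $C$, and a plane at $\sigma$ which contains the tangent line of $C$ and is not tangent to $D$. Lemma~\ref{lem:surface}, with $F=B$ and $F'=\emptyset$, gives a surface $S$ as in Lemma~\ref{lem:relation} with $\Gamma_1=\overline{C}$ and $m_1=1$.

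Let $R$ be the semilocal ring of $S$ at $S\cap B$ and at the generic points of the $\Gamma_j$. Let $R'$ be its quotient corresponding to the reduced curve $\bigcup_j\Gamma_j$. Take $\mathfrak{f}$ to be divisible by every non-archimedean place in $C_\infty$ and by the $\Gamma_1$-component of the conductor of $R'$ in its normalization. If $g\equiv 1\pmod{\mathfrak{f}}$, then $(g,1,\ldots,1)$ is a unit of $R'$. Units lift along surjections of semilocal rings, and we apply Lemma~\ref{lem:relation} to a lift.
\end{proof}

We recall the main theorem of class field theory in Wiesend's form. Let $W$ be a connected regular scheme, flat, separated, and of finite type over $\ZZ$. Its class group is
$$\mathcal{C}(W)=\coker\Bigl(\bigoplus_C\kappa(C)^\times\longrightarrow Z_0(W)\oplus\bigoplus_C\bigoplus_{v\in C_\infty}\kappa(C)_v^\times\Bigr),$$
where $C$ runs over the integral closed curves in $W$. It carries the quotient of the direct sum topology. Frobenius elements and local reciprocity maps define a homomorphism $\mathcal{C}(W)\to\pi_1^{\ab}(W)$.

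\begin{theorem}[Wiesend, Kerz--Schmidt~\cite{Wie,KS}]\label{thm:wiesend}
The map $\mathcal{C}(W)\to\pi_1^{\ab}(W)$ is surjective, and every open subgroup of $\mathcal{C}(W)$ is the preimage of an open subgroup of $\pi_1^{\ab}(W)$.
\end{theorem}

\begin{proposition}\label{prop:galois}
The group $A$ is finite. The map $Z_0(D^\circ)\to A$ is the composite of the Artin map with a continuous surjection $\bigoplus_i\pi_1^{\ab}(W_i)\to A$ which kills the complex conjugation of every real point of $D^\circ$. If $B=\emptyset$, then $A=\CH_0(D)$.
\end{proposition}

\begin{proof}
Let $W$ be one of the $W_i$. It is flat over $\ZZ$, because $D$ contains no component of a fiber of $X$. Let $C\subseteq W$ be a curve. By Lemma~\ref{lem:modulus} and weak approximation, the homomorphism $g\mapsto-\dv(g)\in A$ extends from $\kappa(C)^\times$ to a homomorphism on $\bigoplus_{v\in C_\infty}\kappa(C)_v^\times$ which has open kernel and is trivial on the archimedean factors. Together with $Z_0(W)\to A$, these maps define a homomorphism $\mathcal{C}(W)\to A$ with open kernel. By Theorem~\ref{thm:wiesend}, it factors through a finite quotient of $\pi_1^{\ab}(W)$.

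The complex conjugation of a real algebraic point is the image of $-1$ in an archimedean factor, so it is killed. Such points are dense among all real points, and the image of complex conjugation in $A$ is locally constant.

If $B=\emptyset$, the moduli $\mathfrak{f}$ are trivial, so $A$ is a quotient of $\CH_0(D)$. The two groups agree because intersection with the Cartier divisor $D$ respects rational equivalence~\cite[Corollary~2.4.1]{Ful}.
\end{proof}

\begin{remark}
Characters of $A$ play the role of residues of Brauer classes. Let $\alpha\in\Br(U_k)$. Choose a finite set $T$ of places, containing the archimedean ones, outside which $\alpha$ extends over $U$ and has invertible order. Include in $B$ the fibers of $D$ over $T$. For a horizontal admissible cycle $z$, the sum of the local invariants of $\alpha(z)$ at the places outside $T$ is the value on $z\cdot D$ of the residue of $\alpha$. The Brauer--Manin obstruction thus uses Artin symbols of the same kind as $\partial z$. The group $A$ has the advantage that we never need to construct a Brauer class with given residues.
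\end{remark}

\section{Integral points of prescribed degree}

We now pass from cycles to points.

\begin{proposition}\label{prop:points}
Suppose that $U_k$ is smooth and geometrically connected. For every sufficiently large multiple $d$ of $\delta(U)$, there are infinitely many extensions $K/k$ of degree $d$ generated by a point of $U(\OO_K)$.
\end{proposition}

\begin{proof}
Integral points over some extension exist by~\cite{Rum,MB}. Choose finitely many closed points $z_j$ of $U_k$ whose closures in $X$ miss $D$ and whose degrees have greatest common divisor $\delta(U)$. By Bertini's theorem in the form of~\cite{KA}, a smooth projective compactification of $U_k$ contains a smooth geometrically connected curve through the $z_j$. Let $S$ be the normalization of the corresponding closed surface in $X$, so that $S_k$ is this curve. Let $\Gamma\subseteq S$ be the preimage of $D$.

Every large multiple $d$ of $\delta(U)$ is the degree of an effective divisor $\Delta=\sum_jn_jz_j$ on $S_k$. Its closure $\overline{\Delta}$ misses $\Gamma$. For $d$ large, Riemann--Roch gives a function $t$ on $S_k$ which has polar divisor exactly $\Delta$ and vanishes on the subscheme $\Gamma_k$. After multiplying $t$ by a non-zero integer, we may assume that it is regular on $S-\overline{\Delta}$ and vanishes on $\Gamma$.

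For every non-zero $\lambda\in\OO$, the function $1+\lambda t$ is a unit along $\Gamma$. Hence the closure of the fiber of $t\colon S_k\to\PP^1_k$ over $-1/\lambda$ misses $\Gamma$. By Hilbert's irreducibility theorem, we can choose $\lambda$ so that this fiber is the spectrum of a field of degree $d$ which is linearly disjoint from any given finite extension of $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The description of $A$ is Proposition~\ref{prop:galois}, and (1) is Corollary~\ref{cor:criterion}. The horizontal components of a cycle disjoint from $D$ are the images of integral points, and its vertical components have degree $0$. So the degrees of such cycles form the group $\delta(U)\ZZ$. Now (2) follows from (1) and Proposition~\ref{prop:points}. Part (3) follows from Lemma~\ref{lem:moving} and Proposition~\ref{prop:galois}.
\end{proof}

\begin{example}
The simplest case is classical. Let $X=\PP^1_\ZZ$, and let $D$ be defined by $2x^2+xy+3y^2$. Then $A$ is the class group $\ZZ/3$ of $\QQ(\sqrt{-23})$. The section $(1:0)$ generates $\CH_1(X)$ and meets $D$ in a non-principal prime. So $\delta(U)=3$, although $U$ has points over $\QQ$ and over every $\ZZ_p$.
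\end{example}

\section{The characters of a discriminant}\label{sec:disc}

In this section we compute the characters of $A$ when $D$ is a discriminant. To cover quotients by finite groups, we allow a small singular locus in the ambient scheme.

Let $\overline{Y}$ be a projective flat $\OO$-scheme. Let $Y\subseteq\overline{Y}$ be an open subscheme which is smooth of relative dimension $n$ and has geometrically connected generic fiber. Let $E$ be a vector bundle of rank $r$ on $\overline{Y}$, where $1\leq r\leq n$. We assume that the fibers of $\overline{Y}-Y$ have dimension at most $r-2$; for $r=1$ this means that $Y=\overline{Y}$. Put $V=\H^0(\overline{Y},E)$. We also assume that, for every algebraically closed field $\kappa$ over $\OO$ and all distinct points $y\in Y(\kappa)$ and $y'\in\overline{Y}(\kappa)$, the maps
\begin{equation}\label{eq:jets}
V\otimes\kappa\to E_\kappa/\mm_y^3E_\kappa\qquad\text{and}\qquad V\otimes\kappa\to E_\kappa/\mm_y^2E_\kappa\oplus E_\kappa/\mm_{y'}^2E_\kappa
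\end{equation}
are surjective. This holds if $E$ is the tensor product of a globally generated bundle with the cube of a very ample line bundle.

Let $X$ be the projective bundle of lines in $V$. Let $U\subseteq X$ parametrize the sections whose zero scheme lies in $Y$ and is smooth of codimension $r$. A point of $U(\OO_K)$ thus gives a smooth projective subscheme of $Y_{\OO_K}$.

Let $P=\PP(E|_Y)$, whose points are pairs $(y,\lambda)$ with $\lambda$ a non-zero linear form on $E_y$, up to scalars. It has relative dimension $n+r-1$. A section $f$ of $E$ gives the section $F=\lambda(f)$ of $\OO_P(1)$. The $1$-jet of $F$ vanishes at $(y,\lambda)$ exactly when $f(y)=0$ and $\lambda\circ df_y=0$. Define
$$\widetilde{D}=\{(p,f)\in P\times_\OO X:\text{ the $1$-jet of $F$ vanishes at }p\},$$
and let $\nu\colon\widetilde{D}\to X$ be the projection. By~\eqref{eq:jets}, $\widetilde{D}$ is a projective bundle over $P$, of dimension $\dim X-1$.

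Let $B'\subseteq X$ be the closed locus of sections which vanish somewhere on $\overline{Y}-Y$. By~\eqref{eq:jets}, both $B'\subseteq X$ and $\nu^{-1}(B')\subseteq\widetilde{D}$ have codimension at least $2$ in every fiber. The map $\nu$ is proper over $X-B'$, and $D=X-U$ equals $\nu(\widetilde{D})\cup B'$. In particular, $U$ is dense in every fiber.

Let $D^\circ$ be the set of points of $X-B'$ over which the geometric fiber of $\nu$ is a single reduced point. It is open in $D$, and $\nu$ is an isomorphism over it. We regard $D^\circ$ also as an open subscheme of $\widetilde{D}$. A point $(p,f)$ outside $\nu^{-1}(B')$ lies in $D^\circ$ exactly when $p$ is the only singular point of the divisor $F=0$ and the Hessian of $F$ at $p$ is invertible.

\begin{lemma}\label{lem:strata}
\begin{enumerate}
\item[\emph{(i)}] The scheme $D^\circ$ is dense in every fiber of $\widetilde{D}\to\Spec\OO$, except that its fibers of characteristic $2$ are empty when $n-r$ is even.
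\item[\emph{(ii)}] Every prime divisor of $\widetilde{D}_k$ outside $D^\circ$ is geometrically irreducible. If $Y(k_v)\neq\emptyset$ for a real place $v$, its $k_v$-points are Zariski dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a geometric point $p=(y,\lambda)$ of $P$. In suitable local coordinates $x$ on $Y$ and $\mu$ on the fiber of $P\to Y$, we have $F=f_r+\sum_{i<r}\mu_if_i$. If $F$ is singular at $p$, its quadratic part is $q(x)+\mu\cdot Mx$, where $q$ is a quadratic form and $M$ is an $(r-1)\times n$ matrix. By~\eqref{eq:jets}, $q$ and $M$ are arbitrary. The Hessian is invertible if and only if $M$ has rank $r-1$ and the polar form of $q$ is non-degenerate on $\ker M$. This is possible unless the characteristic is $2$ and $\dim\ker M=n-r+1$ is odd.

If $M$ has rank $r-1$, there is no other singular point over $y$. A singularity at a given point over $y'\neq y$ imposes $n+r$ further independent conditions, and that point has $n+r-1$ parameters. This proves (i).

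It follows that $\widetilde{D}_k-D^\circ$ is the union of $\nu^{-1}(B')_k$ and the images of three varieties. The first parametrizes $(p,f)$ with a second singular point over some $y'\neq y$. The other two parametrize $(p,f)$ with a line in the kernel of the Hessian, which either is or is not tangent to the fiber of $P\to Y$. The conditions on $f$ are linear and of constant rank in each case: in addition to those defining $\widetilde{D}$, there are $n+r$, $n$, and $n+r-1$ of them, respectively. So each of the three varieties is empty or is obtained from $Y_k$ or $Y_k\times Y_k$ by forming projective bundles and open subschemes. It is thus geometrically irreducible, with dense $k_v$-points if $Y(k_v)\neq\emptyset$. A prime divisor outside $D^\circ$ is the closure of one of the three images, which proves (ii).
\end{proof}

By (i), the set $B=D-D^\circ$ has codimension at least $2$ in $X$, so the preceding sections apply. Using Proposition~\ref{prop:galois}, we view a character $\psi$ of $A$ as an element of $\H^1(D^\circ,\QQ/\ZZ)$ which is trivial at all real points.

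\begin{proposition}\label{prop:unramified}
Let $\psi$ be a character of $A$. Put $\psi'=\psi$ if $Y$ has a real point, and $\psi'=w\psi$ otherwise. Then the restriction of $\psi'$ to $D^\circ_k$ is pulled back from $\H^1(Y_k,\QQ/\ZZ)$. If $n-r$ is odd, then $\psi'$ is pulled back from $\H^1(Y,\QQ/\ZZ)$.
\end{proposition}

\begin{proof}
Let $Z$ be a prime divisor of $\widetilde{D}_k$ outside $D^\circ$. The residue of $\psi$ along $Z$ lies in $\H^0(\kappa(Z),\QQ/\ZZ(-1))$. As $k$ is algebraically closed in $\kappa(Z)$, this group is killed by $w$. So $w\psi$ is unramified along $Z$.

Suppose that $Y$ has a real point. By Lemma~\ref{lem:strata}, $Z$ has a real point at which $\widetilde{D}_k-D^\circ$ is smooth. Choose a real algebraic curve through this point, transverse to $Z$, with local parameter $t$. If $\psi$ were ramified along $Z$, its restriction to $\RR((t))$ would be ramified. The only ramified characters of this field correspond to $\sqrt{t}$ and $\sqrt{-t}$. Each of them is non-trivial at the real points on one side of $t=0$, which is impossible for $\psi$.

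By purity of the branch locus, $\psi'$ extends over $\widetilde{D}_k$. If $n-r$ is odd, $D^\circ$ contains the generic points of all closed fibers of $\widetilde{D}$, so $\psi'$ extends over $\widetilde{D}$. Finally, $\widetilde{D}\to P\to Y$ is a tower of projective bundles, and so induces an isomorphism on fundamental groups, both over $\OO$ and over $k$.
\end{proof}

When $n-r$ is even, we have to bound the ramification at $2$ by hand.

\begin{proposition}\label{prop:two}
Suppose that $k=\QQ$, that $Y$ has a real point, and that $\H^1(Y_{\overline{\QQ}},\QQ/\ZZ)=0$. Then $A=0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:unramified}, a character $\psi$ of $A$ comes from a Dirichlet character $\chi$. It is even, since $D^\circ$ has real points. It is unramified at every prime over which the smooth $\ZZ$-scheme $D^\circ$ has a non-empty fiber. So $\chi=0$ if $n-r$ is odd. If $n-r$ is even, $\chi$ is a character of $\ZZ_2^\times/\{\pm1\}$, and it suffices to show that it kills $1+4\ZZ_2$.

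By the proof of Lemma~\ref{lem:strata}, there is a closed point $b\in X-B'$ of characteristic $2$ at which $F$ has a single singular point, whose quadratic part has a polar form of corank $1$ and is non-zero on the radical. Choose coordinates in which the radical is the last coordinate axis. Setting the other partial derivatives of the universal $F$ equal to zero eliminates the other coordinates. By Weierstrass preparation, $F$ then becomes a unit times $x^2+ax+c$, with $a,c$ in the maximal ideal of $\widehat{\OO}_{X,b}$. Since $V$ generates the $1$-jets of $\OO_P(1)$, we can write
$$\widehat{\OO}_{X,b}=R[[a,c,t_1,\ldots,t_m]],$$
where $R$ is the ring of Witt vectors of $\kappa(b)$. The equations of $\widetilde{D}$ are $a=-2x$ and $c=x^2$, so the equation of $D$ is $a^2-4c$.

Apply Lemma~\ref{lem:surface} with $C=\{b\}$, with the closed sets $B$ and $\emptyset$, and with the plane $a+c=t_1=\cdots=t_m=0$. We obtain a surface $S$ with $\widehat{\OO}_{S,b}=R[[a]]$, on which $c=-a+\rho$ for some $\rho\in(2,a)^2$. The curve $\Gamma=S\cap D$ has the equation $a^2+4a-4\rho$, of Weierstrass degree $2$. After the substitution $a=4a'$ and division by $16$, this equation reduces modulo $2$ to $a'^2+a'$ plus a constant, which is separable. By Hensel's lemma,
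$$\widehat{\OO}_{\Gamma,b}=R+4R'$$
for an \'etale quadratic $R$-algebra $R'$. In particular, the components of $\Gamma$ through $b$ have multiplicity $1$.

Let $u\in 1+4R'$. Choose a function $g$ as in Lemma~\ref{lem:relation} which is very close to $u$ in $\widehat{\OO}_{\Gamma,b}$ and very close to $1$ at the other points of $S\cap B$. We evaluate $\psi$ on the relation given by that lemma. A vertical curve $\Gamma_j$ contributes zero, because a principal divisor on it has degree zero. A horizontal curve contributes $m_j\chi(\mathrm{N}_{\kappa(\Gamma_j)/\QQ}(g))$, because $\chi$ is even. All points of $\Gamma$ of characteristic $2$ lie in $B$. Writing the global norms as products of $2$-adic norms, we find that $\chi(\mathrm{N}_{R'/\ZZ_2}(u))=0$. Since $R'$ is \'etale over $\ZZ_2$, the norm maps $1+4R'$ onto $1+4\ZZ_2$.
\end{proof}

\section{Bertini's theorem and everywhere good reduction}

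We keep the notation of Section~\ref{sec:disc}.

\begin{proof}[Proof of Theorem~\ref{thm:bertini}]
Here $Y=\overline{Y}$. For a $1$-cycle $z$ on $X$, let $h(z)\in\CH_0(\Spec\OO)=\Pic(\OO)$ be the push-forward of $c_1(\OO_X(1))\cap z$. Let $C\to X$ be an admissible curve. On the regular scheme $P\times_\OO C$, the universal jet is a section of $J\boxtimes\OO_X(1)$, and its zero scheme is the zero-dimensional scheme $C_D$. This zero scheme represents the top Chern class. Pushing forward to $P$, we see that for every admissible $z$ the image of $z\cdot D$ in $\CH_0(P)$ is
\begin{equation}\label{eq:chern}
\deg(z)\,c_{n+r}(J)+c_{n+r-1}(J)\cdot h(z).
\end{equation}
Taking $z$ disjoint from $D$ shows that $e$ divides $\delta$.

The projective bundle $X$ has a section over $\OO$. A line in its fiber over a prime $\mathfrak{p}$ has degree $0$, and $h$ sends it to the class of $\mathfrak{p}$. Hence there is a cycle $z$ of degree $e$ for which~\eqref{eq:chern} vanishes. By Lemma~\ref{lem:moving}, we may take $z$ to be admissible.

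Suppose that $n-r$ is odd, and let $\psi$ be a character of $A$. By Proposition~\ref{prop:unramified}, $\psi'$ comes from a character of $\pi_1(P)$. This character is trivial at all real points, since the real points of $D^\circ$ have dense image in those of $P$. By Artin reciprocity on the curves in $P$, it vanishes on rationally trivial $0$-cycles. So $\psi'(z\cdot D)=0$ for every $\psi$. It follows that $\partial z=0$ if $Y$ has a real point, and that $\partial(wz)=0$ in any case. Theorem~\ref{thm:main} now gives (1) and (2).

Under the hypotheses of (3), we have $A=0$ by Proposition~\ref{prop:two}, and $X$ has an admissible cycle of degree $1$.
\end{proof}

\begin{corollary}\label{cor:ci}
Let $Y$ be a smooth projective $\OO$-scheme of relative dimension $n$, with geometrically connected fibers and a real point. Let $L$ be ample, and let $r\geq 1$ be such that $n-r$ is positive and odd. For every sufficiently large and divisible $m$, we have $\delta(U(Y,(L^m)^{\oplus r}))=1$.
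\end{corollary}

\begin{proof}
Here $P=Y\times\PP^{r-1}$ and $c_1(\OO_P(1))=m\,c_1(L)+\xi$, where $\xi$ is the hyperplane class. The class
$$c_{n+r}(J)=c_1(\OO_P(1))\,c_{n+r-1}\bigl(\Omega^1_{P/\OO}\otimes\OO_P(1)\bigr)$$
is a polynomial in $m$ with coefficients in the finite group $\CH_0(P)$. Its constant term is a multiple of $\xi\,c_{r-1}(\Omega^1_{\PP^{r-1}}(1))=\pm\xi^r=0$. So the class vanishes when $m$ kills $\CH_0(P)$, and Theorem~\ref{thm:bertini}(1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
By Proposition~\ref{prop:points}, it suffices in each case to find a parameter space $U$ with $\delta(U)=1$. For (2), apply Theorem~\ref{thm:bertini}(3) to $Y=\PP^n_\ZZ$ and $E=\bigoplus_i\OO_Y(m_i)$. For (4), apply Corollary~\ref{cor:ci} with $r=n-1$; the fibers of $Y$ are geometrically connected by Minkowski's theorem.

For (3), we follow the construction of Godeaux and Serre~\cite{Ser}. Embed $G$ in a perfect alternating group $H$ of order at least $60$. Let $\PP^n_\ZZ$ be the projective space of the regular representation $\ZZ[H]$, and put $r=n-3$. Let $\overline{Y}=\PP^n_\ZZ/H$, and let $Y$ be the image of the locus where $H$ acts freely. In every characteristic, an eigenspace of a non-trivial element of $H$ has dimension at most $|H|/2$. So the fibers of $\overline{Y}-Y$ have dimension at most $r-2$. By purity and Minkowski's theorem, the free locus is simply connected, and hence $\pi_1(Y)=H$.

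Take $E=L^{\oplus r}$, where $L$ is the cube of a very ample line bundle on $\overline{Y}$. Since $Y$ has real points, $n-r$ is odd, and $H$ is perfect, Proposition~\ref{prop:unramified} gives $A=0$. Thus $\delta(U)=1$. A point of $U(\OO_K)$ defines a smooth projective subscheme of $Y_{\OO_K}$. Its preimage $T$ in $\PP^n_{\OO_K}$ is a smooth complete intersection threefold on which $G$ acts freely, so $T/G$ is smooth and projective over $\OO_K$.

By the Lefschetz theorems, a complex fiber of $T$ is simply connected, has torsion-free $\H^3$, and has $\H^2$ generated by the class of the $G$-linearized bundle $\OO_T(1)$. So the corresponding fiber of $T/G$ has fundamental group $G$ and second Betti number $1$. By the Hochschild--Serre spectral sequence, the torsion in its third integral cohomology is $\H^3(G,\ZZ)=\H^2(G,\QQ/\ZZ)$. This is therefore its Brauer group.

Part (1) needs only Proposition~\ref{prop:points}. Put $\phi(x)=\prod_{i=1}^{g+1}(x-s^i)$, and consider the hyperelliptic curve $y^2+\phi(x)y=1$ over $\ZZ[s]$, with its usual two sections at infinity. On this curve, $y$ is a unit on the affine part and $(2y+\phi)^2=\phi^2+4$. So it is smooth, of genus $g$, wherever the resultant $\Delta(s)$ of $\phi^2+4$ and $\phi'$ is invertible. As $s\to+\infty$, the roots of $\phi^2+4$ approach the $s^i$ in pairs, so $\Delta(s)$ is asymptotic to $\prod_i\phi'(s^i)^2$. Hence $\Delta\in\ZZ[s]$ is monic. The monic polynomials $\Delta-1$ and $s\Delta-1$ define cycles of consecutive degrees, finite over $\ZZ$, in $U=\Spec\ZZ[s,1/\Delta]$. Thus $\delta(U)=1$.
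\end{proof}

\begin{remark}
We do not know whether $\delta=e$ holds in Theorem~\ref{thm:bertini} without any hypothesis on real points or parity. By Lemma~\ref{lem:strata}, a further obstruction could only come from a character of $A$ which ramifies along the cuspidal or binodal locus or, when $n-r$ is even, above $2$.
\end{remark}

\begin{thebibliography}{GLL15}

\bibitem[AM]{AM}
B.~Antieau and L.~Meier, \emph{The Brauer group of the moduli stack of elliptic curves}, Algebra Number Theory \textbf{14} (2020).

\bibitem[Aut]{Aut}
P.~Autissier, \emph{Points entiers et th\'eor\`emes de Bertini arithm\'etiques}, Ann. Inst. Fourier \textbf{51} (2001).

\bibitem[BI]{BI}
S.~Bartling and K.~Ito, \emph{Vanishing of Brauer groups of moduli stacks of stable curves}, arXiv:2412.20435.

\bibitem[Che]{Che}
G.~Chenevier, \emph{On smooth projective hypersurfaces over $\ZZ$}, arXiv:2611.41105.

\bibitem[Eke]{Eke}
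T.~Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991).

\bibitem[Ern]{Ern}
R.~Ern\'e, \emph{On the degree of integral points of a projective space minus a horizontal hypersurface}, J. Reine Angew. Math. \textbf{532} (2001).

\bibitem[Fon]{Fon}
J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\ZZ$}, Invent. Math. \textbf{81} (1985).

\bibitem[Ful]{Ful}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GLL13]{GLL13}
O.~Gabber, Q.~Liu, and D.~Lorenzini, \emph{The index of an algebraic variety}, Invent. Math. \textbf{192} (2013).

\bibitem[GLL15]{GLL15}
O.~Gabber, Q.~Liu, and D.~Lorenzini, \emph{Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. \textbf{164} (2015).

\bibitem[KA]{KA}
S.~Kleiman and A.~Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979).

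\bibitem[KaS]{KaS}
K.~Kato and S.~Saito, \emph{Global class field theory of arithmetic schemes}, Contemp. Math. \textbf{55}, Amer. Math. Soc., 1986.

\bibitem[KS]{KS}
M.~Kerz and A.~Schmidt, \emph{Covering data and higher dimensional global class field theory}, J. Number Theory \textbf{129} (2009).

\bibitem[MB]{MB}
L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I, II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989).

\bibitem[Poo03]{Poo03}
B.~Poonen, \emph{Squarefree values of multivariable polynomials}, Duke Math. J. \textbf{118} (2003).

\bibitem[Poo04]{Poo04}
B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. \textbf{160} (2004).

\bibitem[Rum]{Rum}
R.~Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. \textbf{368} (1986).

\bibitem[Ser]{Ser}
J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958.

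\bibitem[Tak]{Tak}
N.~Takeshi, \emph{Family of elliptic curves with good reduction everywhere over number fields of given degree}, Funct. Approx. Comment. Math. \textbf{56} (2017).

\bibitem[Wie]{Wie}
G.~Wiesend, \emph{Class field theory for arithmetic schemes}, Math. Z. \textbf{256} (2007).

\end{thebibliography}

\end{document}
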